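\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*),leftmargin=2.3em}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\an}{\mathrm{an}}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\rP}{\mathrm P}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\FS}{FS}
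\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{The envelope property in families over a Banach ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the envelope property for equidimensional families of unibranch schemes over an arbitrary Banach ring: a supremum of fibrewise plurisubharmonic functions, regularized in the total space, is fibrewise plurisubharmonic. The statement is local, so it covers every real class. The fields of definition of the fibres may have different characteristics, and may be Archimedean or not. For finitely presented projective families both hypotheses are necessary, and together they are equivalent to the joint continuity of fibrewise envelopes. This extends the theorem of Fang, Han and Xia, in which the base is an algebraically closed trivially valued field.
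\end{abstract}

\section{Introduction}

\subsection{The envelope conjecture in families}

Let $A$ be a Banach ring and $X$ a separated $A$-scheme of finite type. The analytification $X^{\an}$ is fibred over the Berkovich spectrum $\cM(A)$. Its fibre over $b$ is the analytification of $X_b=X\otimes_A\cH(b)$, where $\cH(b)$ is the completed residue field. For $A=\Z$, for example, these fields are $\R$, all the $\Q_p$, and the trivially valued fields $\Q$ and $\mathbf F_p$.

A function on an open set $U\subseteq X^{\an}$ is \emph{fibrewise psh} if it is plurisubharmonic (psh) on each $U_b=U\cap X_b^{\an}$, in the sense of Definition~\ref{def:psh}. It may equal $-\infty$ on whole fibres, and no regularity in $b$ is required. We say that $X^{\an}$ has the \emph{envelope property} if, for every family $(u_\alpha)$ of fibrewise psh functions on an open subset that is locally uniformly bounded above, the function
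\[
 \bigl(\sup_\alpha u_\alpha\bigr)^*
\]
is fibrewise psh. The star denotes upper semicontinuous (usc) regularization \emph{in the total space}. For $\theta\in\Pic(X)_\R$, we write $\EP_X(\theta)$ for the same statement about fibrewise psh metrics on $\theta$.

When $A$ is a non-Archimedean field and $X$ is a unibranch projective variety, $\EP_X(\theta)$ is the subject of the envelope conjecture of \cite[\S7]{BE21} and \cite[Conjecture~5.14]{BJ22}. Fang, Han and Xia \cite[Theorem~A]{FHX26} proved it over algebraically closed trivially valued fields.

Over a Banach ring, the envelope property says more than its validity on each fibre, because the regularization sees the neighbouring fibres. It implies that if $b_i\to b$ and $u_i$ is psh on $U_{b_i}$, with a locally uniform upper bound, then the upper limit $\inf_j(\sup_{i\ge j}u_i)^*$ is psh on $U_b$. Here the $u_i$ live over different fields. They may be complex psh functions while $\cH(b)$ is non-Archimedean.

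We say that $U$ has \emph{pure relative dimension $n$} if every irreducible component of a fibre whose analytification meets $U$ has dimension $n$.

\begin{maintheorem}\label{thm:main}
Let $A$ be any Banach ring, $X$ a separated $A$-scheme of finite type, and $U\subseteq X^{\an}$ an open set of pure relative dimension $n$. Let $(u_\alpha)$ be a family of fibrewise psh functions on $U$, locally uniformly bounded above, and let $b\in\cM(A)$.
\begin{enumerate}
\item If $X_b$ is unibranch, then $(\sup_\alpha u_\alpha)^*$ is psh on $U_b$.
\item In general, let $\nu$ be the normalization of $X_b$. There is a unique psh function $w$ on $\nu^{-1}(U_b)$ such that
$(\sup_\alpha u_\alpha)^*(x)=\max_{\nu(y)=x}w(y)$ for all $x\in U_b$.
\end{enumerate}
\end{maintheorem}

No flatness, projectivity or Noetherian hypothesis is made. Suppose now that $X$ is projective, $L$ is ample and $\phi$ is a continuous metric on $L^{\an}$. The \emph{fibrewise envelope} $\rP(\phi)$ is the pointwise supremum of the fibrewise psh metrics $\le\phi$. In this setting the hypotheses of Theorem~\ref{thm:main}(1) cannot be weakened.

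\begin{corollary}\label{cor:characterization}
Let $X$ be projective and finitely presented over a Banach ring $A$, and let $L$ be ample. The following are equivalent:
\begin{enumerate}
\item every $X_b$ is unibranch, and the local fibre dimension is locally constant on $X^{\an}$;
\item $X^{\an}$ has the envelope property;
\item $\EP_X(\theta)$ holds for every $\theta\in\Pic(X)_\R$;
\item $\EP_X(L)$ holds;
\item $\rP(\phi)$ is continuous on $X^{\an}$ for every continuous metric $\phi$ on $L$.
\end{enumerate}
\end{corollary}

It follows that envelopes can be approximated by sections whose degree does not depend on the fibre. For $x\in X_b^{\an}$ put
\[
 \rP_m(\phi)(x)=\sup\Bigl\{\tfrac1m\log|s|(x)+c:\ s\in H^0(X,mL),\ c\in\R,\ \tfrac1m\log|s|+c<\phi\text{ on }X_b^{\an}\Bigr\}.
\]

\begin{corollary}\label{cor:uniform}
Let $X$ be projective over $A$ with fibres of pure dimension $n$, and let $\phi$ be a continuous metric on an ample line bundle $L$. Then $\rP(\phi)$, as a metric on $X^{\an}$, is continuous at every point of a unibranch fibre. If all fibres are unibranch, then $\rP_m(\phi)\to\rP(\phi)$ uniformly on $X^{\an}$.
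\end{corollary}

For $A=\Z$, a single $m$ thus works at all places and modulo all primes. For the hybrid ring of Laurent series, $X$ is a degeneration of complex varieties $X_t$. If $X_{\C((t))}$ is unibranch, the rescaled complex envelopes on $X_t$ then converge to the non-Archimedean envelope. For $A$ an algebraically closed trivially valued field one obtains the theorem of \cite{FHX26}; the definitions are compared in Remark~\ref{rem:BJ}.

\subsection{Proof strategy}

We begin with affine space. An estimate of Ohsawa--Takegoshi type holds over all valued fields with one constant (Theorem~\ref{thm:extension}). It replaces psh functions on the fibres over $b_i$ by polynomials of bounded degree. These polynomials have a limit over an ultraproduct of the fields, which gives the envelope property of $\A^n_A$ (Theorem~\ref{thm:affine}).

For an equidimensional family we push forward along quasi-finite maps to affine spaces, with a weight that selects the diagonal. This shows that the regularized supremum is psh on a dense Zariski open subset of each fibre, and that it is determined by its values there (Proposition~\ref{prop:generic}).

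What remains is a Riemann extension theorem on one fibre (Theorem~\ref{thm:riemann}). We prove it using an alteration and a descent argument. The descent rests on a local criterion for plurisubharmonicity (Proposition~\ref{prop:criterion}), which comes from Tate's acyclicity theorem.

\subsection{Related work}

Over a non-Archimedean field, the envelope property is due to Thuillier \cite{Thu05} for smooth curves. For smooth varieties over discretely or trivially valued fields of residue characteristic zero it is proved in \cite{BFJ16,BJ22}. The papers \cite{GJKM19,FGK} treat positive and mixed characteristic under hypotheses on resolution of singularities. Wu \cite{Wu26} proved it for geometrically unibranch projective varieties over discretely or trivially valued fields of residue characteristic zero. These results and \cite{FHX26} all concern a single field.

Pille-Schneider \cite{PS} introduced psh metrics over Banach rings. His metrics are also positive in the direction of the base, and we do not study that smaller class. Li \cite{Li25} proved hybrid convergence of potentials for degenerating Calabi--Yau manifolds.

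Several ideas below are borrowed. Approximation by means of $L^2$ extension is due to Demailly \cite{Dem92}, and a non-Archimedean extension theorem on the disc to Stevenson \cite{Ste19}. In positive characteristic we use the Frobenius trace, as in the theory of test ideals. In mixed characteristic we use Scholze's approximation lemma \cite{Sch12}. For ultraproducts of valued fields in degeneration problems, see \cite{FG}. Section~\ref{sec:local} adapts the local maximum principle of Rossi \cite{Ros60} and its use by Gamelin and Sibony \cite{GS80}. Descent by norms along projections goes back to Forn\ae ss and Narasimhan \cite{FN80}, and was brought to Berkovich spaces in \cite{Wu26,FHX26}. The use of the Stein factorization of an alteration follows \cite[\S6]{FHX26}.

\subsection{Conventions}

Rings are commutative. Schemes are separated and of finite type over their base. Absolute values satisfy the triangle inequality and may be trivial. Thus a complete Archimedean field is $\R$ or $\C$ with $|\cdot|_\infty^s$, $0<s\le1$. Affinoid spaces need not be strict. The normalization $\nu\colon Y^\nu\to Y$ is that of $Y_{\mathrm{red}}$, and $Y$ is \emph{unibranch} if $\nu$ is bijective. Metrics are written additively, so that a section $s$ defines a singular metric $\log|s|$.

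\section{Preliminaries}

\subsection{Analytification over a Banach ring}

For $X=\Spec S$, the space $X^{\an}$ consists of the multiplicative seminorms on $S$ that are bounded on $A$, with the topology of pointwise convergence; see \cite[Chapter~1]{Ber90} and \cite[\S1]{PS}. It is locally compact and Hausdorff. A closed subset on which a finite set of generators of $S$ is bounded is compact. The general case is obtained by gluing, and $X^{\an}$ is compact if $X$ is projective.

For a proper map $\pi\colon V\to V'$ of locally compact spaces, put $\pi_*u(z)=\sup_{\pi(x)=z}u(x)$, with $\sup\varnothing=-\infty$. This operation preserves upper semicontinuity. Hence, for $u$ locally bounded above,
\begin{equation}\label{eq:push-star}
 (\pi_*u)^*=\pi_*(u^*).
\end{equation}

\begin{lemma}\label{lem:proper}
Let $\pi\colon X\to X'$ be quasi-finite and $x\in X^{\an}$. There are arbitrarily small open neighbourhoods $V$ of $x$ such that $V\cap\pi^{-1}(\pi(x))=\{x\}$ and $\pi$ maps $V$ properly to an open set $V'\subseteq X'^{\an}$.
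\end{lemma}

\begin{proof}
The fibre through $x$ is finite. Let $W$ be a relatively compact open neighbourhood of $x$ whose closure meets this fibre only in $x$. Take $V'=X'^{\an}\setminus\pi(\partial W)$ and $V=W\cap\pi^{-1}(V')$.
\end{proof}

\subsection{Plurisubharmonic functions}

Let $N$ be an affinoid space over a complete non-Archimedean field. We write $\FS(N)$ for the set of \emph{Fubini--Study functions}
\[
 \frac1m\max_{0\le j\le r}\{\log|f_j|+c_j\},\qquad m\in\Z_{>0},\quad f_j\in\cO(N),\quad f_0=1,\quad c_j\in\R.
\]
They are continuous and separate points. They are stable under finite maxima, sums and positive rational multiples. For $\phi\in C^0(N)$, the function
\[
 \rP_N(\phi)=\sup\{\psi\in\FS(N):\psi\le\phi\}
\]
is bounded and lower semicontinuous.

A function $u\colon N\to[-\infty,\infty)$ is \emph{regularizable} if it is the limit of a decreasing net in $\FS(N)$. Equivalently,
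\begin{equation}\label{eq:regularizable}
 u\text{ is usc, and }u\le\rP_N(\phi)\text{ for every continuous }\phi>u.
\end{equation}
Indeed, by compactness a net decreasing to $u$ is eventually below $\phi$. Conversely, apply \eqref{eq:regularizable} to $\phi-2\epsilon$ with $\epsilon>0$ small. Compactness gives $\psi\in\FS(N)$ with $u<\psi+\epsilon<\phi$. Thus the strict majorants of $u$ in $\FS(N)$ form a net decreasing to $u$.

We use the same notation for a closed polydisc $N$ over an Archimedean field. In that case we work on $N(\C)$ and take the $f_j$ to be complex polynomials. A function on $\C^n$ is psh if and only if it is regularizable on every closed polydisc, by \cite[Proposition~3.1]{Dem92}.

\begin{definition}\label{def:psh}
Let $Y$ be a scheme over a complete valued field $K$, and $U\subseteq Y^{\an}$ open. A usc function $u\colon U\to[-\infty,\infty)$ is \emph{psh} if:
\begin{enumerate}
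\item for $K$ non-Archimedean, every point has an affinoid neighbourhood on which $u$ is regularizable;
\item for $K$ Archimedean, the pullback of $u$ to every holomorphic disc in $Y(\C)$ lying over $U$ is subharmonic or identically $-\infty$.
\end{enumerate}
A metric on a real line bundle is psh if its local weights are psh.
\end{definition}

Part (1) is a version with nets of the local notion in \cite{Wu26,FHX26}. Part (2) is the usual notion by \cite{FN80}. The choice of local weights is irrelevant by Proposition~\ref{prop:package}(1) below.

The functions $\log|f|$ are psh. The class is stable under finite maxima, sums, positive rational multiples and addition of constants. It is also stable under pullback by morphisms and by ground field extensions. It does not change if $Y$ is replaced by $Y_{\mathrm{red}}$, or $K$ by a finite extension over which $Y$ is a scheme.

The next lemma turns local functions into global ones.

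\begin{lemma}\label{lem:cutoff}
Let $X$ be affine over $A$, let $U\subseteq X^{\an}$ be an open neighbourhood of $x$, and let $k>0$. There are $g\in\cO(X)$ with $g(x)\ne0$ and a real-valued function $\rho=\max_j\{\log|f_j|+c_j\}$, with finitely many $f_j\in\cO(X)$, such that the following holds. For $u\colon U\to[-k,0]$, put
\[
 \widetilde u=\max\{u+\log|g|,\rho\}\ \text{ on }U,\qquad \widetilde u=\rho\ \text{ on }X^{\an}\setminus U.
\]
Then $\widetilde u=u+\log|g|$ near $x$, and $\widetilde u=\rho$ outside a fixed compact subset of $U$. In particular $\widetilde u$ is fibrewise psh if $u$ is.
\end{lemma}

\begin{proof}
Choose $h_1,\dots,h_r\in\cO(X)$, including generators, such that $U$ contains every point at which all the $|h_j|$ are close enough to $|h_j(x)|$. Let $g$ be the product of those $h_j$ with $h_j(x)\neq0$. For $t_j>|h_j(x)|$ and $0<s<|g(x)|$ close to these bounds, the set
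\begin{equation}\label{eq:laurent}
 \{|h_j|\le t_j\text{ for all }j,\ |g|\ge s\}
\end{equation}
is a compact neighbourhood of $x$ in $U$. It equals $\{\log|g|\ge\rho\}$ for $\rho=\max\{\log s,\max_j(\log|gh_j|-\log t_j)\}$. Moreover $\log|g(x)|>\rho(x)$. Now replace $(g,\rho)$ by $(g^l,l\rho)$ with $l$ large.
\end{proof}

\section{Local regularization}\label{sec:local}

\subsection{A criterion for regularizability}

In this subsection the ground field $K$ is non-Archimedean and $N$ is an affinoid space. We start with a local maximum principle.

\begin{lemma}\label{lem:rossi}
Let $\phi\in C^0(N)$, let $V\subseteq N$ be open, and let $v$ be regularizable on an affinoid domain containing $\overline V$. If $v<\phi$ on $\overline V$ and $v<\rP_N(\phi)$ on $\partial V$, then $v\le\rP_N(\phi)$ on $V$.
\end{lemma}

\begin{proof}
By compactness there is $\psi\in\FS(N)$ with $\psi\le\phi$ and $v<\psi$ on $\partial V$. Replace $v$ by a Fubini--Study majorant that is still $<\phi$ on $\overline V$ and $<\psi$ on $\partial V$, and then treat its terms one at a time. After multiplying all functions by an integer, we have $v=\log|f|+c$ and $\psi=\max_j\{\log|g_j|+c_j\}$ with $g_0=1$.

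Choose $\delta>0$ with $v<\psi-2\delta$ on $\partial V$. Cover $N$ by finitely many affinoid domains $N_i$ of two types. Those of type~I lie in $V$. Those of type~II miss the compact subset $\overline V\cap\{v\ge\psi-2\delta\}$ of $V$. Their preimages $W_i$ cover the affinoid space
\[
 W=\{\log|t|+\psi\le0\}\subseteq N\times\A^1.
\]
Put $F_i=(tf)^k$ for type~I and $F_i=0$ for type~II. On an overlap of domains of different types, $|tf|\le e^{-c-2\delta}$. Hence the coboundary of $(F_i)$ has norm $O(e^{-k(c+\delta)})$ as $k\to\infty$. The \v Cech complex of a finite affinoid covering is exact and admissible \cite[Proposition~2.2.5]{Ber90}. So there is $F\in\cO(W)$ with $|F-F_i|\le Ce^{-k(c+\delta)}$ on $W_i$, where $C$ is independent of $k$.

Let $h\in\cO(N)$ be the coefficient of $t^k$ in $F$. The fibre of $W$ over $y$ is the disc of radius $e^{-\psi(y)}$. For large $k$, Cauchy's inequality therefore gives
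\[
 |h-f^k|<e^{k(\psi-c)}\ \text{ on type I},\qquad |h|<e^{k(\psi-c)}\ \text{ on type II}.
\]
Thus $v'=k^{-1}\log|h|+c$ is at most $\phi$, hence at most $\rP_N(\phi)$. At the points of $V$ where $v>\psi$ we have $v=v'$. At the other points of $V$ we have $v\le\psi\le\rP_N(\phi)$.
\end{proof}

\begin{lemma}\label{lem:localize}
Let $F$ be a usc function on $N$ with finite maximum, and let $V_1,\dots,V_r$ be open sets covering its set of maximum points. For every $\epsilon>0$ there is $\rho\in\FS(N)$ with $|\rho|<\epsilon$ such that all maximum points of $F+\rho$ lie in a single $V_i$.
\end{lemma}

\begin{proof}
Choose compact sets $C_i\subseteq V_i$ whose interiors cover the maximum points of $F$. By compactness there are $\rho_1,\dots,\rho_s\in\FS(N)$ such that, for each $i$, the map $(\rho_1,\dots,\rho_s)$ has disjoint images on $C_i$ and on $N\setminus V_i$. For small $\tau\in\R^s$, the maximum points of $F_\tau=F+\sum\tau_j\rho_j$ lie in $\bigcup C_i$.

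The function $\tau\mapsto\max F_\tau$ is convex, so it is differentiable at some small $\tau$ with positive coordinates. Each maximum point $y$ of $F_\tau$ gives a subgradient $(\rho_j(y))_j$, so these vectors all coincide. Hence the maximum points lie in one $V_i$. This condition is open in $\tau$, so we may take $\tau$ rational.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $Y$ be a $K$-scheme, $Z\subseteq Y$ closed and $U\subseteq Y^{\an}$ open. Let $u$ be usc on $U$ and psh on $U\setminus Z^{\an}$. Assume that there is $d\ge1$ with the following property: for every $x\in U\cap Z^{\an}$ and every real $t>u(x)$, there is a psh function $v$ near $x$ with
\begin{equation}\label{eq:barrier}
 v=u\ \text{ on }Z^{\an},\qquad v\le\tfrac1du+\bigl(1-\tfrac1d\bigr)t.
\end{equation}
Then $u$ is regularizable on every affinoid domain $N\subseteq U$. In particular this conclusion holds for every psh function on $U$.
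\end{proposition}

\begin{proof}
Let $\phi>u$ be continuous on $N$, and put $P=\rP_N(\phi)$. We must show that $u\le P$.

\emph{Step 1: a reduction.} We prove the following for any usc function $u<\phi$ on $N$ and any subset $S\subseteq N$. Suppose that $u\le P$ off $S$. Suppose also that for $x\in S$ and $-\infty<u(x)<t$ there is a function $v$, regularizable on an affinoid neighbourhood of $x$ in $N$, that satisfies \eqref{eq:barrier} with $S$ in place of $Z^{\an}$. Then $u\le P$.

Assume that $\delta=\max(u-P)>0$, and put $\epsilon=\delta/(8d)$. Every maximum point $x$ lies in $S$. Let $v_x$ be the function given for $t=u(x)+\epsilon$. Choose an open neighbourhood $V_x$ of $x$ in $N$ such that $\overline V_x$ lies in the domain of $v_x$, and such that $P>P(x)-\epsilon$ and $\phi>u(x)$ on $\overline V_x$. By \eqref{eq:barrier},
\begin{equation}\label{eq:gap}
 v_x<\phi+\epsilon\ \text{ on }\overline V_x,\qquad
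 v_x-P\le\bigl(1-\tfrac1d\bigr)(\delta+2\epsilon)\le\delta-6\epsilon\ \text{ on }\overline V_x\setminus S.
\end{equation}
Lemma~\ref{lem:localize} gives $\rho\in\FS(N)$ with $|\rho|<\epsilon$ such that the set $M$ of maximum points of $u+\rho-P$ lies in one $V_x$. The maximum $\delta'$ exceeds $\delta-\epsilon$, so $M\subseteq S$.

Since $v_x=u$ on $S$, \eqref{eq:gap} shows that $v_x+\rho-P$ equals $\delta'$ on $M$ and is smaller on $\overline V_x\setminus M$. For small $\eta>0$, the function $v_x+\rho-\delta'+\eta$ is therefore $<\phi$ on $\overline V_x$, $<P$ on $\partial V_x$, and $>P$ on $M$. This contradicts Lemma~\ref{lem:rossi}.

\emph{Step 2: conclusion.} Let $h_j\in\cO(N)$ be finitely many generators of the ideal of $Z$. Put $\ell=\max_j\log|h_j|-C$, with $C$ so large that $\ell\le0$. For rational $a>0$, apply Step~1 to $u+a\ell$ with $S=N$, $d=1$ and $v=u+a\ell$. Letting $a\to0$ gives $u\le P$ off $Z^{\an}$. Now apply Step~1 to $u$ with $S=N\cap Z^{\an}$.
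\end{proof}

\subsection{Properties of psh functions}

\begin{proposition}\label{prop:package}
Let $Y$ be a scheme over any complete valued field $K$, and $U\subseteq Y^{\an}$ open.
\begin{enumerate}
\item Psh functions on $U$ are stable under limits of decreasing nets and under locally uniform limits. In particular $t\log|f|$ is psh for $f$ invertible and $t\in\R$.
\item Let $Z\subseteq Y$ be closed and nowhere dense, and let $u$ be psh on $U$. Then $u(x)=\limsup_{y\to x,\,y\notin Z^{\an}}u(y)$ for $x\in U\cap Z^{\an}$.
\item Let $\pi\colon Y\to S$ be quasi-finite, with $S$ normal and integral of dimension $n$. Assume that $U$ meets only $n$-dimensional components of $Y$ and maps properly to an open set $U'\subseteq S^{\an}$. If $u$ is psh on $U$, then $\pi_*u$ is psh on $U'$.
\item If $Y$ is connected and projective, every psh function on $Y^{\an}$ is constant.
\item Let $K'/K$ be a complete extension, $p\colon\A^{n,\an}_{K'}\to\A^{n,\an}_K$ the projection, and $g\in K'[z_1,\dots,z_n]$. Then $p_*\log|g|$ is psh.
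\item Let $Y\subseteq\mathbf P^l_K$ be closed, $u$ a psh metric on $\cO_Y(1)$, and $\phi>u$ a continuous metric. Then $u$ is bounded above by the supremum of the metrics $\frac1m\log|s|+c\le\phi$, where $s$ is a form of degree $m\geq1$ over $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $K$ is Archimedean. Then (1), (2) and (4) follow by restriction to curves, and (5) is clear. In (3), $\pi_*u$ is psh off a nowhere dense Zariski closed set, and by (2) it is the upper limit of its values there. So it is psh by the Riemann extension theorem on normal complex spaces \cite{GR56}. For (6), $u$ extends to a psh metric on $\mathbf P^l$ by \cite[Theorem~B]{CGZ13}, and such a metric is a decreasing limit of Fubini--Study metrics; see \cite{Dem92} and \cite[\S7]{BE21}. Over $\R$, one takes real and imaginary parts of high powers of $s$.

Now let $K$ be non-Archimedean.

(1) By compactness, condition \eqref{eq:regularizable} passes to decreasing limits, so Proposition~\ref{prop:criterion} applies. A uniform limit can be made decreasing by adding constants.

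(2) After a ground field extension, $K$ is algebraically closed and nontrivially valued, and $x$ is rational. Pull $u$ back to the normalization of a curve through $x$ that is not contained in $Z$. On a small closed disc around a preimage of $x$, every regularizable function is maximal at the Gauss point. The images of these Gauss points lie outside $Z^{\an}$ and tend to $x$.

(3) Discard the components of dimension less than $n$. By Zariski's main theorem, $Y$ is then dense and open in a scheme $\overline Y$ finite over $S$. By properness, $U$ is open and closed in the preimage of $U'$ in $\overline Y^{\an}$. Extend $u$ by $-\infty$, and treat the components separately. We may thus assume that $Y$ is integral, $\pi$ is finite and surjective, and $U=\pi^{-1}(U')$.

A point of $U'$ has a neighbourhood $N'\subseteq U'$ of the form \eqref{eq:laurent}. Shrink $S$ so that it is affine and $g$ is invertible. Then $\cO(Y)$ is dense in the algebra of the affinoid domain $\pi^{-1}(N')$, on which $u$ is regularizable. Since $\pi_*$ commutes with maxima and decreasing limits, it suffices to treat $\log|f|$ for $f\in\cO(Y)$. By normality, the minimal polynomial $Q=T^e+a_1T^{e-1}+\dots+a_e$ of $f$ has coefficients in $\cO(S)$. The map $Y\to\Spec\cO(S)[T]/(Q)$ is surjective, so $\pi_*\log|f|=\max_jj^{-1}\log|a_j|$.

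(4) After a ground field extension, two given points lift to rational points joined by a chain of curves. So it suffices to show that $u(y)\le u(x)$ for distinct rational points $x,y$ of a smooth connected projective curve over an algebraically closed field. Choose a finite map $f\colon Y\setminus\{x\}\to\A^1$. For large $R$ we have $u(y)\le f_*u(\eta_R)$ by (3), where $\eta_R$ is the Gauss point of radius $R$. As $R\to\infty$, the points over $\eta_R$ tend to $x$. Upper semicontinuity finishes the proof.

(5) The fibre $p^{-1}(y)$ is the spectrum of $\cH(y)\widehat\otimes_KK'$. Let $\|\cdot\|_y$ be the tensor norm on this algebra. By the spectral radius formula, $2^{-k}\log\|g^{2^k}\|_y$ decreases to $p_*\log|g|(y)$. So by (1) it suffices to show that $y\mapsto\log\|g\|_y$ is psh for every $g$. Given $\alpha<1$, write $g=\sum g_je_j$ with $g_j\in K[z]$ and with $(e_j)$ an $\alpha$-orthogonal family in $K'$. Then
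\[
 \alpha\max_j|g_j(y)||e_j|\le\|g\|_y\le\max_j|g_j(y)||e_j|,
\]
and we conclude by (1) as $\alpha\to1$.

(6) View metrics as logarithmically homogeneous functions on the affine cone over $Y$. Then $\max\{u,-1\}$ is psh on the cone, being constant near the vertex. It is negative on the compact set $E=\{\phi\le0\}$. Let $y$ be a point of the cone with $u(y)>0$. Regularizability on the intersection of the cone with a large polydisc gives a polynomial $f$ with $|f(y)|>\sup_E|f|$.

The homogeneous components $f_m$ of $f$ satisfy $\sup_E|f_m|\le\sup_E|f|$, because for $y'\in E$ the seminorm $f\mapsto\max_m|f_m(y')|$ is again in $E$. Hence $|f_m(y)|>\sup_E|f_m|$ for some $m$, necessarily positive. The metric $\frac1m\log(|f_m|/\sup_E|f_m|)$ is at most $\phi$ and is positive at $y$. Over any point of $Y^{\an}$ where $u$ is finite, we can choose $y$ with $u(y)>0$ arbitrarily small. This proves (6).
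\end{proof}

\section{The case of affine space}

\subsection{An extension estimate uniform in the field}

For a valued field $K$ and $y\in K^n$, let $D(y,r)\subseteq K^n$ be the closed polydisc of centre $y$ and radius $r$. Put $\|f\|_{y,r}=\sup_{D(y,r)}|f|$.

\begin{theorem}\label{thm:extension}
For every $n$ there is a constant $C_n$ with the following property. Let $K$ be a complete algebraically closed valued field with $|K^\times|=\R_{>0}$. Let $f\in K[z_1,\dots,z_n]$ with $f(0)=1$, let $c\in\Q_{>0}$, and let $0<r<1$. Then there is $g\in K[z_1,\dots,z_n]$ such that $g(0)=1$ and
\begin{equation}\label{eq:extension}
 |g(y)|\le C_nr^{-n}\|f\|_{y,r}^c\qquad\text{for all }y\in D(0,1).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: $K=\C$, with the absolute value $|\cdot|_\infty^s$.} Let $\Omega$ be the open polydisc of Euclidean radius $2$. The Ohsawa--Takegoshi theorem \cite{OT87} gives a holomorphic function $g$ on $\Omega$ such that $g(0)=1$ and $\int_\Omega|g|_\infty^2|f|_\infty^{-2c}$ is bounded in terms of $n$. The polydisc $D(y,r)$ has Euclidean radius $r^{1/s}$. The mean value inequality on it gives
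\[
 |g(y)|_\infty\le Cr^{-n/s}\sup_{D(y,r)}|f|_\infty^c,
\]
with $C\ge1$ depending only on $n$. Raise this to the power $s\le1$. The right-hand side has a positive lower bound on $D(0,1)$. So, after doubling $C$, we may replace $g$ by a Taylor polynomial.

In the remaining steps $K$ is non-Archimedean. We prove \eqref{eq:extension} with any given $\lambda>1$ in place of $C_n$.

\emph{Step 2: a trace estimate.} For $q\ge1$ and a polynomial $h=\sum h_\alpha w^\alpha$, put $Th=\sum h_{q\alpha}z^\alpha$. Write $w^q=(w_1^q,\dots,w_n^q)$. We claim that
\begin{equation}\label{eq:trace}
 |Th(y)|\le r^{-n}\sup\{|h(w)|:w^q\in D(y,r)\}\qquad\text{for }y\in D(0,1).
\end{equation}
Treating the variables one at a time, we may assume that $n=1$. Expansion at infinity shows that $Th(y)$ is the sum of the residues at finite points of
\[
 \frac{h(w)\,w^{q-1}}{w^q-y}\,dw.
\]
The poles lie in the set $\{|w^q-y|\le r\}$, which is a finite disjoint union of discs $D(a,\rho)\subseteq D(0,1)$. On a thin annulus just outside such a disc, $|w^q-y|>r$. The sum of the residues in the disc is the coefficient of $(w-a)^{-1}$ in the Laurent expansion on this annulus. By Cauchy's inequality, its absolute value is at most $\rho r^{-1}\|h\|_{a,\rho}$. The ultrametric inequality gives \eqref{eq:trace}.

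\emph{Step 3: residue characteristic $p>0$.} For $y\in D(0,1)$ we have $\|f\|_{y,r}\ge r^{\deg f}\|f\|_{0,1}\ge r^{\deg f}$. So there is a positive $c'\in\Z[1/p]$ with $c'\le c$ and $\|f\|_{y,r}^{c'}\le\lambda\|f\|^c_{y,r}$ for all such $y$.

If $K$ has characteristic $p$, write $c'=a/q$ with $q$ a power of $p$. Define $h$ by $h(w)^q=f(w^q)^a$. Then $g=Th$ satisfies \eqref{eq:extension} by \eqref{eq:trace}. Moreover $\deg g\le c\deg f$.

If $K$ has characteristic zero, then $\mathcal R=K\langle z_1^{1/p^\infty},\dots,z_n^{1/p^\infty}\rangle$ is a perfectoid algebra. Fix $0<\eta<r^{\deg f}$. By the approximation lemma \cite[Corollary~6.7(i)]{Sch12}, there is $F$ in the tilt of $\mathcal R$ such that
\[
 \max\{|F^\sharp|,\eta\}=\max\{|f|,\eta\}\qquad\text{on }\cM(\mathcal R).
\]
The tilt is perfect and $\sharp$ is multiplicative, so $(F^{c'})^\sharp\in\mathcal R$ has absolute value $|F^\sharp|^{c'}$. Approximate it to within $\eta^{c'}$ by a polynomial $h$ in $w=z^{1/q}$, with $q$ a power of $p$. Then $|h(0)|=1$, and $|h(w)|\le\max\{|f(w^q)|,\eta\}^{c'}$ on $D(0,1)$. By \eqref{eq:trace}, $g=Th/h(0)$ satisfies \eqref{eq:extension}.

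\emph{Step 4: residue characteristic zero.} Fix $n$, a degree $e$, and $c=a/a'$ with positive integers $a,a'$. Consider the following first-order sentence in the language of valued fields.
\begin{quote}
For every $f$ of degree $\le e$ with $f(0)=1$, and all $\beta,\gamma$ with $0<|\beta|<1<|\gamma|$, there is $g$ of degree $\le ce$ with $g(0)=1$ such that, for every $y\in D(0,1)$, some $y'\in D(y,|\beta|)$ satisfies $|\beta^ng(y)|^{a'}\le|\gamma|^{a'}|f(y')|^a$.
\end{quote}
By Step~3, it holds in an algebraically closed nontrivially valued field of each positive characteristic. Hence it holds in a nonprincipal ultraproduct of these fields, which has residue characteristic zero. The theory of algebraically closed nontrivially valued fields of residue characteristic zero is complete \cite{Rob56}. So the sentence holds in $K$.
\end{proof}

\subsection{Passage to the limit fibre}

\begin{theorem}\label{thm:affine}
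For every Banach ring $A$, the space $\A^{n,\an}_A$ has the envelope property.
\end{theorem}

\begin{proof}
Let $u$ be a supremum of fibrewise psh functions on an open set, locally bounded above. The question is local, so assume that $u\le0$. By Proposition~\ref{prop:package}(1), it suffices to treat $\max\{u,-k\}$ for each $k$. By Lemma~\ref{lem:cutoff}, we may then assume that $u$ is defined on all of $\A^{n,\an}_A$.

Let $\mathbb D(R)\subseteq\A^{n,\an}_A$ be the closed polydisc of radius $R$. Fix $b$ and $R$, and put $N=\mathbb D(R)_b$. Let $\phi>u^*$ be continuous on $N$, and let $x\in N$, $t<u^*(x)$ and $\epsilon>0$. By \eqref{eq:regularizable}, it suffices to prove that
\begin{equation}\label{eq:goal}
 t\le\rP_N(\phi)(x)+2\epsilon.
\end{equation}

\emph{Step 1: uniform choices.} Extend $\phi$ to a continuous function on the compact space $\mathbb D(11R)$. After adding a continuous function that vanishes on $N$, we have $\phi>u^*$ everywhere on it.

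Consider the polydisc of radius $11R$ in $\A^{2n,\an}_A$, with coordinates $(y,y')$. The continuous function $\phi(y)-\phi(y')$ vanishes where $\max_j|y_j-y'_j|=0$. By compactness there is $0<r<R$ such that
\begin{equation}\label{eq:modulus}
 |\phi(y)-\phi(y')|\le\epsilon\qquad\text{whenever }\max_j|y_j-y_j'|\le r.
\end{equation}
This holds for points $y,y'$ of $\mathbb D(11R)$ with values in any valued extension of any $\cH(b')$. Fix an integer $m$ with $2C_n(8R/r)^n\le e^{m\epsilon}$.

\emph{Step 2: polynomials of bounded degree.} Choose a net $x_i\to x$ in $\mathbb D(2R)$ with $u(x_i)>t$. View $x_i$ as a point of $K_i^n$, where $K_i$ is a complete algebraically closed extension of $\cH(x_i)$ with value group $\R_{>0}$.

On the fibre through $x_i$ there is a psh function $\le u$ that exceeds $t$ at $x_i$. It is regularizable on the polydisc of radius $11R$. So there are $f_i\in K_i[z]$ and $a_i\in\Q_{>0}$ with
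\[
 f_i(x_i)=1,\qquad a_i\log|f_i|\le\phi-t\quad\text{on }D(0,11R).
\]
Apply Theorem~\ref{thm:extension} to $f_i$ on $D(x_i,8R)$, with $c=ma_i$. By \eqref{eq:modulus} and the choice of $m$, we obtain $g_i\in K_i[z]$ with
\[
 g_i(x_i)=1,\qquad|g_i|\le\tfrac12e^{m(\phi+2\epsilon-t)}\quad\text{on }D(x_i,8R).
\]
The right-hand side lies between two positive constants independent of $i$. Let $M$ be the upper one. The Taylor coefficient of $g_i$ at $x_i$ of index $\alpha$ has absolute value at most $M(8R)^{-|\alpha|}$. On $D(0,2R)\subseteq D(x_i,4R)$, the terms of degree $>e$ therefore contribute at most $M\sum_{|\alpha|>e}2^{-|\alpha|}$.

Truncate at a large degree $e$ independent of $i$. We obtain polynomials $g_i$ of degree $\le e$, with uniformly bounded coefficients, such that
\begin{equation}\label{eq:bounded-degree}
 g_i(x_i)=1,\qquad|g_i|\le e^{m(\phi+2\epsilon-t)}\quad\text{on }D(0,2R).
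\end{equation}

\emph{Step 3: the ultraproduct.} Let $\mathcal U$ be an ultrafilter containing the tails of the net. Let $K^*$ be the ring of bounded families in $\prod K_i$, modulo the kernel of the multiplicative seminorm $(a_i)\mapsto\lim_{\mathcal U}|a_i|$. It is a valued field with value group $\R_{>0}$. It is algebraically closed, since monic polynomials of fixed degree with bounded coefficients have bounded roots. The map $A\to K^*$ induces the seminorm $b$, so the completion $K'$ of $K^*$ is an extension of $\cH(b)$.

The $g_i$ define $g\in K^*[z]$. The $x_i$ define a point $x^*\in(K^*)^n$ over $x$, and $g(x^*)=1$. Any $y\in D(0,R)\subseteq(K^*)^n$ is represented by points $y_i\in D(0,2R)$. Along $\mathcal U$, their images in $\A^{n,\an}_A$ converge to the image of $y$. So the inequality in \eqref{eq:bounded-degree} holds for $g$ at $y$. Such points $y$ are dense in $N_{K'}$, so it holds on $N_{K'}$.

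By Proposition~\ref{prop:package}(5), the function $m^{-1}p_*\log|g|+t$ is psh on the fibre over $b$, hence regularizable on $N$. It is at most $\phi+2\epsilon$ on $N$ and at least $t$ at $x$. This proves \eqref{eq:goal}.
\end{proof}

\section{Equidimensional families}

\begin{proposition}\label{prop:generic}
Let $X$ be affine over $A$, let $\pi\colon X\to\A^n_A$ be quasi-finite, and let $U\subseteq X^{\an}$ be open of pure relative dimension $n$. Let $u$ be a supremum of fibrewise psh functions on $U$, locally bounded above. For every $b\in\cM(A)$ there is a closed subset $Z\subseteq X_b$ of dimension less than $n$ such that:
\begin{enumerate}
\item $u^*$ is psh on $U_b\setminus Z^{\an}$;
\item $u^*(x)=\limsup_{y\to x,\ y\in U_b\setminus Z^{\an}}u^*(y)$ for $x\in U_b\cap Z^{\an}$.
\end{enumerate}
If $\pi$ is \'etale, one can take $Z=\varnothing$.
\end{proposition}

\begin{proof}
Put $\kappa=\Frac(A/\ker b)$. Let $\Gamma$ be the closure of the complement of the diagonal in $X_\kappa\times_{\A^n}X_\kappa$. It has dimension at most $n$, and its intersection with the diagonal is nowhere dense in it. Identify the diagonal with $X_\kappa$, and let $Z\subseteq X_b$ be the base change of this intersection. Then $\dim Z<n$. If $\pi$ is \'etale, the diagonal is open and $Z=\varnothing$.

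Let $x\in U_b$. Choose $V\subseteq U$ and $V'$ as in Lemma~\ref{lem:proper}.

(1) Assume that $x\notin Z^{\an}$. Complete $\pi$ to a closed embedding $X\subseteq\A^{n+l}_A$, and consider the quasi-finite map
\[
 \Pi=\pi\times\mathrm{id}\colon X\times\A^l\longrightarrow\A^{n+l}_A,\qquad\Pi^{-1}(X)=X\times_{\A^n}X.
\]
Choose a regular function on $X_\kappa\times_{\A^n}X_\kappa$ that vanishes on $\Gamma$ but not at the diagonal point defined by $x$. After clearing denominators, it lifts to $e\in\cO(X\times\A^l)$. Let $e_0\in\cO(X)$ be the restriction of $e$ to the diagonal, so that $e_0(x)\ne0$.

Let $\widetilde V$ and $\widetilde V'$ be the preimages of $V$ and $V'$ in $(X\times\A^l)^{\an}$ and $\A_A^{n+l,\an}$. Then $\Pi\colon\widetilde V\to\widetilde V'$ is proper, $\widetilde V$ has pure relative dimension $n+l$, and $V\subseteq\widetilde V'$. Put
\[
 F=\Pi_*(u+\log|e|)\qquad\text{on }\widetilde V'.
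\]
By Proposition~\ref{prop:package}(3), $F$ is a supremum of fibrewise psh functions. It is locally bounded above, so $F^*$ is fibrewise psh by Theorem~\ref{thm:affine}.

On $V$ we have $F\ge u+\log|e_0|$, hence $F^*\ge u^*+\log|e_0|$. On the other hand $F^*\le\Pi_*(u^*+\log|e|)$, since the right-hand side is usc. Over a point of $V_b$, the function $e$ vanishes at every point of the fibre of $\Pi$ other than the diagonal one. Therefore $F^*=u^*+\log|e_0|$ on $V_b$. Since $e_0$ is invertible near $x$, the function $u^*$ is psh near $x$ in $U_b$.

(2) Push $u$ forward along $\pi\colon V\to V'$. By \eqref{eq:push-star}, Proposition~\ref{prop:package}(3) and Theorem~\ref{thm:affine}, the function $\pi_*(u^*)$ is psh on $V'_b$. Its value at $\pi(x)$ is $u^*(x)$. Proposition~\ref{prop:package}(2), applied to the closure of $\pi(Z)$, gives $u^*(x)\le\sup_{V_b\setminus Z^{\an}}u^*$. Since $V$ is arbitrarily small and $u^*$ is usc, this proves (2).
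\end{proof}

\begin{corollary}\label{cor:smooth-riemann}
Let $Y$ be smooth over a complete non-Archimedean field $K$, let $Z\subseteq Y$ be closed and nowhere dense, and let $U\subseteq Y^{\an}$ be open. Every psh function $u$ on $U\setminus Z^{\an}$ that is locally bounded above on $U$ extends to a psh function on $U$.
\end{corollary}

\begin{proof}
An extension is unique by Proposition~\ref{prop:package}(2), so the question is local. We may assume that $Y$ is affine and \'etale over $\A^n_K$, and that $\ell=\max_j\log|h_j|-C\le0$ on $U$, where the $h_j$ generate the ideal of $Z$.

For rational $a>0$, extend $u+a\ell$ by $-\infty$ across $Z^{\an}$. This function is psh, since its maximum with any constant is constant near $U\cap Z^{\an}$. By the \'etale case of Proposition~\ref{prop:generic} with $A=K$, the function $(\sup_a(u+a\ell))^*$ is psh. It equals $u$ off $Z^{\an}$.
\end{proof}

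\section{Descent through the normalization}

\begin{proposition}\label{prop:descent}
Let $\mu\colon Y'\to Y$ be a projective birational morphism of integral schemes over a complete non-Archimedean field $K$. Let $u$ be a function on an open set $U\subseteq Y^{\an}$. If $u\circ\mu$ is psh, then $u$ is psh.
\end{proposition}

\begin{proof}
Since $\mu$ is proper and surjective, $u$ is usc. Let $Z\subsetneq Y$ be the smallest closed subset such that $u$ is psh on $U\setminus Z^{\an}$. Suppose that $Z\neq\varnothing$, and let $\zeta$ be the generic point of one of its components. We show that $u$ is psh over a Zariski neighbourhood of $\zeta$, which is a contradiction. We may shrink $Y$ around $\zeta$ freely. So let $Y$ be affine of dimension $n$, and let $Z$ be irreducible of dimension $e<n$.

\emph{Step 1: a projection.} Lift a transcendence basis of $K(Z)$ to $z_1,\dots,z_e\in\cO_{Y,\zeta}$, and put $F=K(z_1,\dots,z_e)\subseteq\cO_{Y,\zeta}$. Choose a primitive element of the separable closure of $F$ in $K(Z)$, with minimal polynomial $Q$ over $F$. It has infinitely many lifts to $\cO_{Y,\zeta}$, so some lift $z_{e+1}$ satisfies $Q(z_{e+1})\ne0$. Complete $Q(z_{e+1})$ to a system of parameters of $\cO_{Y,\zeta}$ by $z_{e+2},\dots,z_n$.

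Then $\pi=(z_1,\dots,z_n)$ is quasi-finite at $\zeta$, with purely inseparable residue extension. After shrinking $Y$, the map $\pi\colon Y\to\A^n$ is quasi-finite, $\pi|_Z$ is radicial, and $\pi^{-1}(\overline{\pi(Z)})=Z$. Thus every point of $Z^{\an}$ is the only point of its fibre in $Y^{\an}$.

\emph{Step 2: a norm.} Embed $Y$ as an open subscheme of an integral scheme $\overline Y$ finite over $\A^n$. Let $T$ be the normalization of $\A^n$ in a finite normal extension of $K(z_1,\dots,z_n)$ containing $K(Y)$. Let $G$ be the automorphism group of this extension, and $q\colon T\to\overline Y$ the induced map. Since the extension is normal, $G$ acts transitively on the fibres of $T^{\an}\to\A^{n,\an}$.

The morphism $\mu$ is the blow-up of an ideal, which we extend to $\overline Y$. Let $T'\to T$ be the blow-up of the product of its pullbacks by the maps $q\circ\gamma$, $\gamma\in G$.

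Let $x\in U\cap Z^{\an}$ and $t>u(x)$. By Lemma~\ref{lem:proper}, choose an open neighbourhood $V\subseteq\{u<t\}$ of $x$ that is proper over an open set $V'\subseteq\A^{n,\an}$. Then $V$ is open and closed in the preimage of $V'$ in $\overline Y^{\an}$. Let $u_0$ be equal to $u-t$ on $V$ and to $0$ on the rest of this preimage. The $G$-invariant function
\[
 \sum_{\gamma\in G}u_0\circ q\circ\gamma
\]
descends to a function $\sigma\le0$ on $V'$, whose pullback to $T'$ is psh.

The map $T'\to\A^n$ is finite over a dense Zariski open set, and there $\sigma$ is psh by Proposition~\ref{prop:package}(3). By Corollary~\ref{cor:smooth-riemann}, this restriction extends to a psh function $\sigma'$ on $V'$. The pullbacks of $\sigma$ and $\sigma'$ to $T'$ agree by Proposition~\ref{prop:package}(2). Hence $\sigma=\sigma'$ is psh.

\emph{Step 3: conclusion.} For $\tau\in T^{\an}$ over $V'$, count the $\gamma\in G$ with $q(\gamma\tau)\in V$. This defines a locally constant function on $V'$. After shrinking $V'$ and $V$, it is a constant $k$ with $1\le k\le|G|$.

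For $y\in V$, the number $\sigma(\pi(y))$ is a sum of $k$ values of the negative function $u-t$. They are taken at points of $V$ in the fibre of $y$, and one of these points is $y$. If $y\in Z^{\an}$, all of them are $y$. So $v=t+k^{-1}\sigma\circ\pi$ satisfies \eqref{eq:barrier} with $d=|G|$. Proposition~\ref{prop:criterion} shows that $u$ is psh.
\end{proof}

\begin{lemma}\label{lem:unibranch}
A scheme $Y$ over a complete valued field is unibranch if and only if $\nu^{\an}$ is injective. In that case $\nu^{\an}$ is a homeomorphism.
\end{lemma}

\begin{proof}
Absolute values extend to all finitely generated extensions in the non-Archimedean case, so injectivity of $\nu^{\an}$ implies that of $\nu$. In the Archimedean case it implies injectivity on closed points. This suffices, because two points over a nonclosed point $\xi$ give two points over a general closed point of $\overline{\{\xi\}}$.

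Conversely, let $\nu$ be bijective. A closed point carries a single absolute value, the ground field being complete. So it suffices to show that the residue extension over each nonclosed point $\xi$ is purely inseparable.

Suppose that it is not. Then there are a dense affine open $S\subseteq\overline{\{\xi\}}$ and a monic $Q\in\cO(S)[T]$, of degree $\ge2$ and with invertible discriminant, such that $\nu^{-1}(S)_{\mathrm{red}}$ surjects onto $\Spec\cO(S)[T]/(Q)$. Let $C\subseteq S$ be a closed integral curve. Choose $a\in\cO(C)$ with a pole of large order at every place at infinity. Then $Q(a)$ also has a pole at every such place, so it vanishes at some point of $C$. There $Q$ is separable and has a linear factor. The fibre of $\nu$ then has at least two points, a contradiction.

The last assertion holds because $\nu^{\an}$ is proper and surjective.
\end{proof}

\begin{theorem}\label{thm:riemann}
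Let $Y$ be a scheme over a complete valued field $K$, let $Z\subseteq Y$ be closed and nowhere dense, and let $U\subseteq Y^{\an}$ be open. Let $u$ be psh on $U\setminus Z^{\an}$ and locally bounded above on $U$. Denote by $\overline u$ its extension to $U$ by upper limits. Then $u\circ\nu$ extends uniquely to a psh function $w$ on $\nu^{-1}(U)$, and $\overline u=\nu_*w$. If $Y$ is unibranch, then $\overline u$ is psh.
\end{theorem}

\begin{proof}
Once $w$ exists, its uniqueness and the identity $\overline u=\nu_*w$ follow from Proposition~\ref{prop:package}(2) and \eqref{eq:push-star}. For $K$ Archimedean, $w$ exists by \cite{GR56}.

Let $K$ be non-Archimedean. To construct $w$, we may assume that $Y$ is normal and integral. By \cite[Theorem~4.1 and Remark~4.2]{dJ96}, there is a projective alteration $Y'\to Y$ with $Y'$ smooth over a finite extension of $K$. Let
\[
 Y'\xrightarrow{\ \mu\ }T\xrightarrow{\ h\ }Y
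\]
be its Stein factorization. By Corollary~\ref{cor:smooth-riemann}, the pullback of $u$ extends to a psh function $w'$ on the preimage of $U$ in $Y'^{\an}$. The fibres of $\mu^{\an}$ are analytifications of connected projective schemes. By Proposition~\ref{prop:package}(4), we thus have $w'=w_T\circ\mu$ for some function $w_T$. Since $\mu$ is birational, $w_T$ is psh by Proposition~\ref{prop:descent}. By Proposition~\ref{prop:package}(3), $w=h_*w_T$ is psh, and it extends $u$.

Finally, let $Y$ be unibranch. Its irreducible components are disjoint, and $\overline u\circ\nu=w$ by Lemma~\ref{lem:unibranch}. For $K$ non-Archimedean, $\overline u$ is psh by Proposition~\ref{prop:descent}. For $K$ Archimedean, it is psh because a germ of holomorphic disc lifts to $Y^\nu$ after a ramified base change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $w$ is unique by Proposition~\ref{prop:package}(2), so both assertions are local on $X$. The fibre dimension at each point of $U$ is $n$. By \cite[Tag 00QE]{Stacks}, we may therefore assume that $X$ is affine and quasi-finite over $\A^n_A$.

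Put $u=\sup_\alpha u_\alpha$, and let $Y$ be the union of the $n$-dimensional components of $X_b$. Then $U_b\subseteq Y^{\an}$. By Proposition~\ref{prop:generic}, $u^*|_{U_b}$ is psh off a nowhere dense closed subset of $Y$, and it is the extension by upper limits of this restriction. Theorem~\ref{thm:riemann} gives (1) and (2).
\end{proof}

\section{Envelopes in projective families}

In this section $X$ is projective over $A$, $L$ is ample and $\phi$ is a continuous metric on $L$.

\begin{lemma}\label{lem:lsc}
Each $\rP_m(\phi)$ is lower semicontinuous on $X^{\an}$, and $\rP(\phi)=\sup_m\rP_m(\phi)$.
\end{lemma}

\begin{proof}
Since $X^{\an}$ is compact, an inequality $\frac1m\log|s|+c<\phi$ on one fibre persists on the nearby fibres. This proves the first assertion.

Embed $X$ by a multiple of $L$. By Proposition~\ref{prop:package}(6), the envelope on $X_b^{\an}$ is computed by forms with coefficients in $\cH(b)$. By density, we may take the coefficients in $\Frac(A/\ker b)$. Clearing denominators only changes the constant $c$, so we may take them in $A$.
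\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
By Theorem~\ref{thm:main}, $\rP(\phi)^*$ is psh on each unibranch fibre. It is at most $\phi$, so it equals $\rP(\phi)$ on that fibre. Together with Lemma~\ref{lem:lsc}, this proves continuity there.

Assume that all fibres are unibranch. The sequence $m\rP_m(\phi)$ is superadditive, so the lower semicontinuous metrics $\rP_{k!}(\phi)$ increase to the continuous metric $\rP(\phi)$. By Dini's lemma the convergence is uniform. For large $m$, the bundle $mL$ is globally generated, so $\rP_m(\phi)-\phi$ is bounded. Superadditivity then gives uniform convergence of the whole sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:characterization}]
Under (1), $X^{\an}$ is covered by open sets of pure relative dimension. So $(1)\Rightarrow(2)$ by Theorem~\ref{thm:main}. The implications $(2)\Rightarrow(3)\Rightarrow(4)$ are clear, and $(4)\Rightarrow(5)$ follows as in the preceding proof.

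$(5)\Rightarrow(4)$. On each fibre, $\rP(\phi)$ is an increasing limit of continuous psh metrics by Lemma~\ref{lem:lsc}. The limit is uniform by Dini's lemma, so $\rP(\phi)$ is fibrewise psh. Let $u$ be a supremum of fibrewise psh metrics, bounded above. For continuous $\phi\ge u^*$ we have $u^*\le\rP(\phi)\le\phi$. So $u^*$ is the limit of the decreasing net $(\rP(\phi))_\phi$, and is fibrewise psh.

$(4)\Rightarrow(2)$. Work near a point $x$ of an affine open set $X_s$, with $s\in H^0(X,lL)$. As in Theorem~\ref{thm:affine}, we may assume that $-k\le u_\alpha\le0$ and apply Lemma~\ref{lem:cutoff}. Choose $m$ such that all the $f_js^m$ extend to sections on $X$. Then $(ml)^{-1}(\widetilde u_\alpha+m\log|s|)$ extends to a fibrewise psh metric on $L$. Applying (4) to these metrics shows that $(\sup_\alpha u_\alpha)^*$ is fibrewise psh near $x$.

$(2)\Rightarrow(1)$. \emph{Step 1: the fibres are unibranch.} Compare \cite[Theorem~5.12]{BJ22}. Extending functions by $-\infty$ shows that each $X_b^{\an}$ has the envelope property. Let $Y$ be an affine open subset of $(X_b)_{\mathrm{red}}$. Suppose that $y_1\ne y_2$ in $(Y^\nu)^{\an}$ have the same image $x$. Choose $f\in\cO(Y^\nu)$ with $|f(y_1)|\ne|f(y_2)|$, and a nonzerodivisor $h$ in the conductor.

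Near $x$ we have $\log|h|\le c$ for some $c$. The functions $u_m=m^{-1}(\log|hf^m|-c)$ are psh, since $hf^m\in\cO(Y)$. Hence $(\sup_mu_m)^*\circ\nu$ is psh. It agrees with $\log|f|$ off $\{h=0\}$, and so everywhere by Proposition~\ref{prop:package}(2). This contradicts $|f(y_1)|\neq|f(y_2)|$. By Lemma~\ref{lem:unibranch}, $X_b$ is unibranch.

\emph{Step 2: limits of components.} By Step~1, the components of each fibre are disjoint. Let $x_i\to x$ in $X^{\an}$, and let $Y_i$ and $Y$ be the components of the fibres through these points. We claim that every open set $W\subseteq X^{\an}$ meeting $Y^{\an}$ meets $Y_i^{\an}$ for all large $i$.

Let $u$ be $0$ on the components of fibres that miss $W$, and $-\infty$ on the others. It is fibrewise psh, so $u^*$ is constant on $Y^{\an}$ by Proposition~\ref{prop:package}(4). Since $u^*=-\infty$ on $W$, we get $u^*(x)=-\infty$. This proves the claim.

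\emph{Step 3: the dimension.} Put $n=\dim Y$. Choose an affine open $X'\subseteq X$ with $x\in X'^{\an}$ and a quasi-finite map $\pi\colon X'\to\A^n_A$. Then $\dim Y_i\le n$ for large $i$. Suppose that $\dim Y_i<n$ along a subnet.

Since $X'$ is defined by finitely many equations, B\'ezout's inequality bounds the degrees of the components of its fibres. So $\pi(Y_i\cap X')$ lies in a hypersurface $\{h_i=0\}$, over an algebraic closure of the field of the fibre, of degree at most some $e$ independent of $i$. Let $M$ be the number of monomials of degree $\le e$. At a zero of $h_i$ with nonzero coordinates, the two largest terms of $h_i$ differ in absolute value by a factor of at most $M$. By the pigeonhole principle, among any $M^2+1$ such zeros there are two, $z$ and $z'$, such that
\begin{equation}\label{eq:slab}
 \bigl|\langle\alpha-\beta,\log|z|-\log|z'|\rangle\bigr|\le2\log M
\end{equation}
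for some exponents $\alpha\ne\beta$ of degree $\le e$. Here $\log|z|=(\log|z_1|,\dots,\log|z_n|)$.

On the other hand, $\pi$ is dominant on $Y\cap X'$, and each set $\{\log|z|=\tau\}$, $\tau\in\R^n$, is Zariski dense. So we can choose $M^2+1$ points of $(Y\cap X')^{\an}$ whose images have nonzero coordinates and violate \eqref{eq:slab} for every pair of points and all $\alpha\ne\beta$. This is an open condition. By Step~2, $(Y_i\cap X')^{\an}$ also contains such points for large $i$, a contradiction.
\end{proof}

\begin{remark}\label{rem:BJ}
Let $X$ be an integral unibranch projective variety over an algebraically closed trivially valued field, and let $\theta\in\Pic(X)_\R$. The trivial metric identifies metrics on $\theta$ with functions. We check that the psh metrics $u\not\equiv-\infty$ of Definition~\ref{def:psh} form exactly the class $\PSH(X,\theta)$ of \cite{BJ22,FHX26}.

Members of $\PSH(X,\theta)$ are psh by Proposition~\ref{prop:package}(1), since the trivial metric on an ample class is psh. For ample $\theta$, the converse follows from Proposition~\ref{prop:package}(6) and stability under decreasing limits \cite[Proposition~2.1(1)]{FHX26}.

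For general $\theta$, we may assume that $X$ is normal, as $\PSH$ descends through the normalization \cite[Theorem~8.3]{FHX26}. Let $E$ be an effective Cartier divisor with $\theta+[E]$ ample, and put $e_E=\log|s_E|$ for its canonical section $s_E$. Then $u+e_E\in\PSH(X,\theta+[E])$, and its homogeneous Legendre slices are at most $e_E$. By homogeneous division \cite[Theorem~7.2]{FHX26}, they have the form $e_E+q_\lambda$ with $q_\lambda\in\PSH(X,\theta)$. Thus $u=\sup_\lambda(q_\lambda+\lambda)$ at divisorial points. By \cite[Theorem~A and Proposition~2.3]{FHX26}, $u$ agrees there with some $u'\in\PSH(X,\theta)$. Then $u+e_E=u'+e_E$ everywhere, for every such $E$, and so $u=u'$.

For classes that are not ample, this comparison of definitions uses the main theorem of \cite{FHX26}. The proofs of Theorem~\ref{thm:main} and its corollaries do not.
\end{remark}

\end{document}
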